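\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem*{Conjecture*}{Conjecture}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bS{\mathbb S}
\def\cI{\mathcal I}
\def\cA{\mathcal A}
\def\cU{\mathcal U}
\def\cH{\mathcal H}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator\Hull{Hull}
\DeclareMathOperator\tr{tr}
\DeclareMathOperator\sign{sign}

\title{Adaptive stencils and the diameter of lattice polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\delta(d,k)$ be the largest graph diameter of a polytope with vertices in $\{0,\dots,k\}^d$. In fixed dimension $d\geq 3$, this quantity was known to lie between multiples of $k^{d/(d+1)}$ and of $k$. Deza, Manoussakis and Onn conjectured that it is attained by a zonotope.

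We prove that $\delta(d,k)/k^{d/(d+1)}$ converges as $k\to\infty$. The limit is an explicit constant times the largest diameter, in Blaschke's affine metric, of a convex hypersurface contained in the unit cube. It has order $d$, whereas the corresponding limit for zonotopes is bounded. The conjecture fails in every dimension $d\geq3$, for all large $k$.

The proofs describe a polytope by anisotropic stencils of irreducible vectors. These are averaged over rotations for the upper bound, and chosen adaptively for the lower bound.
\end{abstract}

The diameter of a polytope is the least $n$ such that any two of its vertices are joined by a path of at most $n$ edges. It limits the performance of any simplex method. Since many polytopes of combinatorial optimization have small integer coordinates, much attention has been given to
\begin{equation*}
\delta(d,k):=\max\{\text{diameter of }\Hull(X);\ X\subseteq\{0,\dots,k\}^d\}.
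\end{equation*}
We are interested in its growth when $d$ is fixed and $k\to\infty$. The earlier work known to us may be sorted by technique.

\begin{itemize}
\item (Induction on the dimension) Naddef \cite{Naddef} proved $\delta(d,1)=d$, and Kleinschmidt and Onn \cite{KO} proved $\delta(d,k)\leq kd$. After an improvement by Del Pia and Michini \cite{DPM}, Deza and Pournin \cite{DP18} obtained $\delta(d,k)\leq kd-\lceil 2d/3\rceil-(k-3)$ for $k\geq3$. All these bounds are linear in $k$. The bound $O(k^{d(d-1)/(d+1)})$ of Andrews \cite{Andrews} on the number of vertices is weaker when $d\geq3$.

\item (Polygons) In the plane the diameter is half the number of vertices, rounded down, and $\delta(2,k)\sim 6(k/2\pi)^{2/3}$, see \cite{AZ}. B\'ar\'any and Prodromou \cite{BP} replaced the square with an arbitrary convex container, and expressed the constant through the affine perimeter.

\item (Zonotopes) The best lower bounds come from Minkowski sums of short lattice segments \cite{DMO}. Let $\delta_z(d,k)$ be the largest diameter of such a sum that fits in $[0,k]^d$ up to translation. Deza, Pournin and Sukegawa \cite{DPS} proved that
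\begin{equation}
\label{eq:Zono}
\delta_z(d,k)\sim z_d\,k^{\frac d{d+1}},\qquad z_d:=\left(\frac{2^{d-1}(d+1)^d}{d!\,\zeta(d)}\right)^{\frac1{d+1}},
\end{equation}
and the exact value of $\delta_z(d,k)$ is given in \cite{DP22}.

\item (Curves in the normal fan) Analyses of the shadow vertex method view an edge path as a curve in the space of linear objectives, and count the walls that it crosses, see e.g.\ \cite{DH}. We adopt this viewpoint. The bounds of \cite{DH} depend on the width of the normal cones, which here can be a large negative power of $k$.
\end{itemize}

Zonotopes are optimal in the plane, and in several small cases. This led to the following statement.

\begin{Conjecture*}[Deza, Manoussakis, Onn \cite{DMO}]
The value $\delta(d,k)$ is attained by a zonotope, that is, $\delta(d,k)=\delta_z(d,k)$. Moreover $\delta(d,k)\leq\lfloor (k+1)d/2\rfloor$.
\end{Conjecture*}

We determine the asymptotics of $\delta(d,k)$ in every dimension, and we disprove the first assertion. Our approach shares some features with an idea of Mirebeau \cite{Mirebeau}, introduced for optimization over discrete convex functions on a planar grid. He attaches to each point a \emph{stencil} of irreducible vectors, which adapts to the local anisotropy of the function. He then estimates the stencils one vector at a time, in average over the orientations of the grid, and deduces a bound on the length of a sequence of edge flips.

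We borrow the language of stencils for the support function of a lattice polytope, and likewise count one vector at a time. The stencil at a direction $u$ consists of the irreducible edge directions whose walls pass close to $u$. Its second moment consumes curvature, hence room in the cube, whereas its first moment produces graph distance. A zonotope draws all its stencils from one fixed set of generators. We show that the stencils may instead be chosen anew at each $u$, and we find the best choice.

\section{Main results}

We fix $d\geq2$. We denote by $\bS$ the unit sphere of $\R^d$, by $\omega_m$ the volume of the unit ball of $\R^m$, and by $\sigma_K(u):=\max_{x\in K}\<x,u\>$ the support function of a compact convex set $K$. For standard facts on support functions and normal cones we refer to \cite{Schneider}.

The cube plays no special role at first. Given a convex body $\Omega\subseteq\R^d$, let $\delta(\Omega,k)$ be the largest diameter of a polytope with vertices in $\Z^d\cap k\Omega$.

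\subsection{Graph diameter and affine diameter}

\begin{Definition}
A convex body $K$ is regular if $\sigma_K$ is $C^\infty$ away from the origin, and if for all $u\in\bS$ the restriction $R_u$ of $D^2\sigma_K(u)$ to $u^\perp$ is positive definite. Its affine metric is the Riemannian metric on $\bS$ defined by
\begin{equation}
\label{eq:Metric}
g_u(\tau,\tau'):=(\det R_u)^{\frac1{d+1}}\<R_u\tau,\tau'\>,\qquad \tau,\tau'\in u^\perp.
\end{equation}
The affine diameter $\Delta(K)$ is the geodesic diameter of $(\bS,g)$. We set
\[
\Delta^*(\Omega):=\sup\{\Delta(K);\ K\subseteq\Omega\text{ regular}\}.
\]
\end{Definition}

The Gauss map identifies $g$ with Blaschke's metric $\kappa^{-1/(d+1)}\,\mathrm{II}$ on $\partial K$, where $\kappa$ is the Gauss curvature and $\mathrm{II}$ the second fundamental form. The affine diameter is translation invariant, and $\Delta(\lambda K)=\lambda^{d/(d+1)}\Delta(K)$. In particular, the supremum $\Delta^*(\Omega)$ is unchanged if $K$ is required to lie in the interior of $\Omega$.

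\begin{Theorem}
\label{th:Limit}
For every $d\geq2$ and every convex body $\Omega\subseteq\R^d$,
\begin{equation*}
\lim_{k\to\infty}\frac{\delta(\Omega,k)}{k^{d/(d+1)}}=\gamma_d\,\Delta^*(\Omega),\qquad\text{where}\quad
\gamma_d:=\left(\frac{\omega_{d-1}\,(d+1)^d}{\zeta(d)\,(d+2)^{(d+2)/2}}\right)^{\frac1{d+1}}.
\end{equation*}
\end{Theorem}

When $d=2$, one has $\gamma_2=3/(2\pi)^{2/3}$ and $\Delta(K)$ is half the affine perimeter, so that we recover the formula of \cite{BP}. When $d\geq3$, even the bound $\delta(d,k)=o(k)$ is new to our knowledge.

\subsection{The cube, and the comparison with zonotopes}

Let $c_d:=\gamma_d\,\Delta^*([0,1]^d)$, so that $\delta(d,k)\sim c_d\,k^{d/(d+1)}$.

\begin{Theorem}
\label{th:Cube}
For all $d\geq2$ one has $d/6\leq\Delta^*([0,1]^d)\leq 6d$.
\end{Theorem}

By Stirling's formula, $\gamma_d\to\sqrt{2\pi\mathrm e}$ and $z_d\to2\mathrm e$ as $d\to\infty$. Hence $c_d$ and $c_d/z_d$ both lie between two universal positive multiples of $d$. Zonotopes thus miss the optimum by a factor proportional to the dimension. They are already beaten in dimension three.

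\begin{Theorem}
\label{th:Conj}
For all $d\geq3$ one has $c_d>z_d$. Consequently $\delta(d,k)>\delta_z(d,k)$ for all sufficiently large $k$.
\end{Theorem}

The second assertion of the conjecture is, on the other hand, true in each fixed dimension for all large $k$, by Theorem \ref{th:Limit}. We do not decide it for the remaining values of $k$.

\subsection{Outline}

Stencils and their moments are introduced in \S\ref{sec:Stencils}. The upper bound of Theorem \ref{th:Limit} occupies \S\ref{sec:Upper}, and the lower bound \S\ref{sec:Lower}. Theorems \ref{th:Cube} and \ref{th:Conj} are obtained in \S\ref{sec:Affine}, by computations that involve only smooth bodies and zonotopes.

\section{Stencils and their moments}
\label{sec:Stencils}

A nonzero vector of $\Z^d$ is \emph{irreducible} if its coordinates are coprime. Let $\cI$ contain one vector from each pair $\pm e$ of irreducible vectors. We use throughout the notation
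\[
L:=k^{\frac1{d+1}},\qquad \nu:=\frac1{2\zeta(d)}.
\]
Irreducible vectors are equidistributed with density $1/\zeta(d)$, by M\"obius inversion. Thus, for any even Riemann integrable function $G$ of compact support,
\begin{equation}
\label{eq:Density}
L^{-d}\sum_{e\in\cI}G(e/L)\to\nu\int_{\R^d}G\qquad\text{as }k\to\infty.
\end{equation}

\subsection{The walls of a lattice polytope}

Let $P$ be a lattice polytope, of any dimension. For $e\in\cI$, let $W_e\subseteq e^\perp$ be the union of the normal cones of the edges of $P$ parallel to $e$. Let $\mu_e$ be the restriction to $W_e$ of the measure $|e|^{-1}\cH^{d-1}$.

A function $\vp$ on the vertices of $P$ is \emph{$1$-Lipschitz} if it varies by at most $1$ along each edge. We extend it almost everywhere to $\R^d$, by giving it the value $\vp(v)$ on the normal cone of the vertex $v$.

\begin{Lemma}
\label{lem:Walls}
If $\vp$ is $1$-Lipschitz, then there are functions $s_e,\ell_e$ on $W_e$ with $|s_e|\leq1\leq\ell_e$ such that, as distributions,
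\begin{equation}
\label{eq:Walls}
D\vp=\sum_{e\in\cI}s_e\,e\,\mu_e,\qquad D^2\sigma_P=\sum_{e\in\cI}\ell_e\,(e\otimes e)\,\mu_e.
\end{equation}
\end{Lemma}

\begin{proof}
Both $\vp$ and $\nabla\sigma_P$ are constant inside the normal cone of each vertex. Each edge has the form $[v,v+\ell e]$, with $e\in\cI$ and $\ell\geq1$ an integer. When its normal cone is crossed in the normal direction $e/|e|$, the gradient $\nabla\sigma_P$ jumps by $\ell e$, and $\vp$ jumps by at most $1$.
\end{proof}

\subsection{The optimal stencil}

In view of \eqref{eq:Density} and \eqref{eq:Walls}, a large stencil at $u$ is modeled by a symmetric set $D\subseteq u^\perp$. We need the set whose first moment in a given direction is the largest, for a given second moment. It consists of two ellipsoids tangent at the origin.

\begin{Lemma}
\label{lem:Optimal}
Let $u\in\bS$, let $R$ be a positive definite operator on $u^\perp$, and let $g$ be associated to $R$ as in \eqref{eq:Metric}. For each nonzero $\tau\in u^\perp$ there is a positive definite operator $A$ on $u^\perp$ such that the set
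\[
D=D(R,\tau):=\{e\in u^\perp;\ \<Ae,e\>\leq|\<e,\tau\>|\}
\]
satisfies, for all $p\in u^\perp$,
\begin{equation}
\label{eq:Moments}
\nu\int_De\otimes e\,de=R,\qquad \nu\int_D\sign\<e,\tau\>\,\<e,p\>\,de=\gamma_d\,\frac{g(\tau,p)}{|\tau|_g}.
\end{equation}
These sets are uniformly bounded when $R$ and $R^{-1}$ are.
\end{Lemma}

\begin{proof}
Identify $u^\perp$ with $\R^{d-1}$, and let $\xi$ be the first basis vector. Let $D_0$ be the union of the two ellipsoids with centers $\pm\alpha\xi$ and semi-axes $\alpha,\beta,\dots,\beta$:
\[
D_0=\{(e_1,e');\ e_1^2/\alpha^2+|e'|^2/\beta^2\leq2|e_1|/\alpha\}.
\]
Put $m:=\nu|D_0|=2\nu\omega_{d-1}\alpha\beta^{d-2}$. The mean of a squared coordinate over the unit ball of $\R^{d-1}$ is $1/(d+1)$. Hence $\nu\int_{D_0}e\otimes e$ is diagonal, with first entry $m\alpha^2(d+2)/(d+1)$ and other entries $m\beta^2/(d+1)$. We choose $\alpha,\beta$ so that all these entries equal $1$, which gives
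\[
m^{\frac{d+1}2}=2\nu\,\omega_{d-1}(d+1)^{\frac{d-1}2}(d+2)^{-\frac12}.
\]
Then $\nu\int_{D_0}\sign(e_1)\,e\,de=m\alpha\,\xi$, and $m\alpha=\sqrt{m(d+1)/(d+2)}=\gamma_d$.

Now let $O$ be an orthogonal map that sends $\xi$ to $R^{1/2}\tau/|R^{1/2}\tau|$. Set $t:=(\det R)^{-1/(2d+2)}$ and $D:=tR^{1/2}OD_0$. This change of variables turns $e_1$ into a positive multiple of $\<e,\tau\>$, so $D$ has the required form. Its Jacobian is $t^{d-1}(\det R)^{1/2}=t^{-2}$. The second moment therefore becomes $R$. The signed first moment becomes $\gamma_dt^{-1}R\tau/\<R\tau,\tau\>^{1/2}$, which is \eqref{eq:Moments} since $g=t^{-2}R$.
\end{proof}

\section{Upper bound, by averaging over orientations}
\label{sec:Upper}

We show here that $\limsup\delta(\Omega,k)/L^d\leq\gamma_d\Delta^*(\Omega)$. Constants $c,C>0$ depend only on $\Omega$ and $d$, and $k\geq2$. We use two facts on functions of bounded variation in a ball $B\subseteq\R^d$ of radius $\rho$, see \cite{AFP}:
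\begin{itemize}
\item (Poincar\'e) The mean over $B$ of $|\vp-\bar\vp|$, where $\bar\vp$ is the mean of $\vp$, is at most $C\rho^{1-d}|D\vp|(B)$.
\item (Compactness) A sequence that is bounded in $BV(B)$ has a subsequence that converges in $L^1(B)$.
\end{itemize}

\subsection{From individual vertices to averages}

The normal cone of a vertex can be tiny, so that an average could overlook it. We rule this out by the dyadic chaining of Morrey and Campanato. Let $M_\rho\vp(u)$ denote the mean of $\vp$ over the ball $B(u,\rho)$.

\begin{Lemma}
\label{lem:Variation}
Let $P\subseteq k\Omega$ be a lattice polytope and let $\vp$ be $1$-Lipschitz. For all $u\in\bS$ and $0<\rho\leq2$,
\[
\rho^{1-d}\,|D\vp|(B(u,\rho))\leq C\big(\rho^{\frac1{d+1}}L^d+k^{\frac{d-1}d}\big).
\]
\end{Lemma}

\begin{proof}
Write $B:=B(u,\rho)$. By \eqref{eq:Walls}, $|D\vp|(B)\leq\sum_e\cH^{d-1}(W_e\cap B)$. We split this sum at $|e|=\lambda$, where $\lambda:=\min\{(2k/\rho)^{1/(d+1)},k^{1/d}\}\geq1$.

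Short vectors. If $|e|\leq\lambda$ and $e^\perp$ meets $B$, then $|\<e,u\>|\leq\rho\lambda$. Counting along lines parallel to the axis of the largest coordinate of $u$, we find at most $C\lambda^{d-1}(1+\rho\lambda)$ such vectors. Each contributes at most $C\rho^{d-1}$.

Long vectors. Take a smooth $\chi\geq0$, equal to $1$ on $B$ and supported in $B(u,2\rho)$, with $|\nabla\chi|\leq2/\rho$. By \eqref{eq:Walls}, and since $|\nabla\sigma_P|\leq Ck$,
\[
\sum_e|e|\,\cH^{d-1}(W_e\cap B)\leq\int\chi\,\tr D^2\sigma_P=-\int\<\nabla\chi,\nabla\sigma_P\>\leq Ck\rho^{d-1}.
\]
The vectors with $|e|>\lambda$ therefore contribute at most $Ck\rho^{d-1}/\lambda$.

Altogether $\rho^{1-d}|D\vp|(B)\leq C(\lambda^{d-1}+\rho\lambda^d+k/\lambda)$. Inserting the value of $\lambda$ gives the result.
\end{proof}

\begin{Proposition}
\label{prop:Chain}
Under the same assumptions, each vertex $v$ of $P$ admits a direction $u_v\in\bS$ such that, for all $0<\rho\leq2$,
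\begin{equation}
\label{eq:Chain}
|\vp(v)-M_\rho\vp(u_v)|\leq C\big(\rho^{\frac1{d+1}}L^d+k^{\frac{d-1}d}\ln k\big).
\end{equation}
\end{Proposition}

\begin{proof}
We may assume that $P$ is not a point. Consider the inequalities $\<w,v-x\>\geq1$, where $x$ ranges over the other vertices. They have a common solution $w$, and their coefficients are integers bounded by $Ck$. Cramer's rule, applied to a minimal face of the solution set, provides a solution with $|w|\leq Ck^d$. The normal cone of $v$ contains $B(w,c/k)$. With $u_v:=w/|w|$, it thus contains $B(u_v,ck^{-d-1})$.

By the Poincar\'e inequality, $|M_{\rho/2}\vp(u_v)-M_\rho\vp(u_v)|$ is bounded by a constant times the right hand side of Lemma \ref{lem:Variation}. After at most $C\ln k$ halvings of the radius, the mean equals $\vp(v)$. Summing these estimates yields \eqref{eq:Chain}.
\end{proof}

The balls $B(u_v,2)$ all contain the unit ball. By \eqref{eq:Chain} with $\rho=2$ and the Poincar\'e inequality, each value $\vp(v)$ is therefore within $CL^d$ of the mean of $\vp$ over the unit ball. Choosing for $\vp$ the graph distance to a vertex, we already obtain the correct order of growth:
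\begin{equation}
\label{eq:Order}
\delta(\Omega,k)\leq C\,k^{\frac d{d+1}}.
\end{equation}

\subsection{An inequality which is stable under averaging}

For $X\in\R^d$, a positive definite matrix $A$, and $u\neq0$, we define
\[
J_{X,A}(u):=\frac\nu{|u|}\int_{u^\perp}\big(|\<X,e\>|-\<Ae,e\>\big)_+\,de.
\]
This is a continuous function of $u$.

\begin{Definition}
Let $\Phi$ be locally integrable and homogeneous of degree $0$, and let $\sigma$ be a support function. The pair $(\Phi,\sigma)$ is admissible if, for all $X$ and $A$ as above, one has as distributions on $\R^d\setminus\{0\}$
\begin{equation}
\label{eq:Admissible}
\<X,D\Phi\>-\tr(A\,D^2\sigma)\leq J_{X,A}.
\end{equation}
\end{Definition}

\begin{Lemma}
\label{lem:LimitAdm}
Let $P_k$ be lattice polytopes and let $\vp_k$ be $1$-Lipschitz on $P_k$. Assume that $\vp_k/L^d\to\Phi$ in $L^1_{\rm loc}$ and $\sigma_{P_k}/k\to\sigma$ locally uniformly, along some sequence $k\to\infty$. Then $(\Phi,\sigma)$ is admissible.
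\end{Lemma}

\begin{proof}
Let $\chi\geq0$ be smooth, with compact support in $\R^d\setminus\{0\}$. Recall that $k=L^{d+1}$. We use \eqref{eq:Walls}, take positive parts, and enlarge each $W_e$ to $e^\perp$. This gives
\[
\int\chi\,\big(L^{-d}\<X,D\vp_k\>-k^{-1}\tr(A\,D^2\sigma_{P_k})\big)\leq L^{-d}\sum_{e\in\cI}G(e/L),
\]
where
\[
G(e):=\frac{(|\<X,e\>|-\<Ae,e\>)_+}{|e|}\int_{e^\perp}\chi\,d\cH^{d-1}.
\]
The function $G$ is even, bounded, compactly supported, and continuous away from $0$. By \eqref{eq:Density} the right hand side tends to $\nu\int G$. Finally $\nu\int G=\int\chi J_{X,A}$, since both sides equal
\[
\lim_{t\to0}\frac\nu{2t}\iint_{|\<u,e\>|<t}\chi(u)\big(|\<X,e\>|-\<Ae,e\>\big)_+\,du\,de.\qedhere
\]
\end{proof}

\begin{Lemma}
\label{lem:SmoothAdm}
If $(\Phi,\sigma_K)$ is admissible, with $K$ regular and $\Phi$ smooth on $\bS$, then $\max\Phi-\min\Phi\leq\gamma_d\Delta(K)$.
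\end{Lemma}

\begin{proof}
Here \eqref{eq:Admissible} holds pointwise. Let $u\in\bS$ and $\tau\in u^\perp\setminus\{0\}$. Take $A$ and $D=D(R_u,\tau)$ from Lemma \ref{lem:Optimal}, and extend $A$ to $\R^d$ by $Au=u$. Since $D^2\sigma_K(u)u=0$, we obtain with $X=\tau$
\[
\<\nabla\Phi(u),\tau\>\leq\tr(AR_u)+\nu\int_D\big(|\<\tau,e\>|-\<Ae,e\>\big)\,de=\gamma_d|\tau|_g,
\]
by \eqref{eq:Moments}. Thus $\Phi$ is $\gamma_d$-Lipschitz for the affine metric.
\end{proof}

\subsection{Proof of the upper bound}

Let $\Lambda:=\limsup\delta(\Omega,k)/L^d$, which is finite by \eqref{eq:Order}. Choose lattice polytopes $P_k\subseteq k\Omega$ with vertices $v_k,v_k'$ at distance $\delta(\Omega,k)$, and let $\vp_k$ be the graph distance to $v_k$. By \eqref{eq:Order} and Lemma \ref{lem:Variation}, the functions $\vp_k/L^d$ are bounded in $BV(B(0,1))$. They are also homogeneous. Hence, along a subsequence realizing $\Lambda$,
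\[
\vp_k/L^d\to\Phi\ \text{ in }L^1_{\rm loc},\qquad P_k/k\to K\subseteq\Omega,\qquad u_{v_k}\to u_0,\qquad u_{v_k'}\to u_1.
\]
The pair $(\Phi,\sigma_K)$ is admissible by Lemma \ref{lem:LimitAdm}. Since $k^{(d-1)/d}\ln k=o(L^d)$, Proposition \ref{prop:Chain} gives for each $0<\rho\leq2$
\begin{equation}
\label{eq:Gap}
M_\rho\Phi(u_1)-M_\rho\Phi(u_0)\geq\Lambda-C\rho^{\frac1{d+1}}.
\end{equation}

We now average over orientations. For $t>0$, let $\eta_t$ be a smooth probability density on $SO(d)$, supported within distance $t$ of the identity. Set
\[
\Phi_t(u):=\int\Phi(\Theta u)\,\eta_t(\Theta)\,d\Theta,\qquad
\sigma_t(u):=t|u|+\int\sigma_K(\Theta u)\,\eta_t(\Theta)\,d\Theta.
\]
These functions are smooth away from $0$, and $\sigma_t$ is the support function of a regular body $K_t$. Condition \eqref{eq:Admissible} is preserved by rotations, since $J_{\Theta X,\Theta A\Theta^{\rm T}}(\Theta u)=J_{X,A}(u)$. It is also preserved by convex combinations, and by adding a convex function to $\sigma$. Thus $(\Phi_t,\sigma_t)$ is admissible.

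As $t\to0$ one has $K_t\to K$, so that $K_t$ lies in a translate of $(1+o(1))\Omega$. Moreover $M_\rho\Phi_t(u_i)\to M_\rho\Phi(u_i)$, because $M_\rho\Phi$ is continuous. Lemma \ref{lem:SmoothAdm} and \eqref{eq:Gap} then yield $\Lambda-C\rho^{1/(d+1)}\leq\gamma_d\Delta^*(\Omega)$. Letting $\rho\to0$ completes the proof.

\section{Lower bound, by adaptive stencils}
\label{sec:Lower}

Fix a regular body $K$ in the interior of $\Omega$, and write $\sigma:=\sigma_K$. Fix also a smooth function $\Phi$ on $\bS$ with $|d\Phi(\tau)|\leq|\tau|_g$, extended by homogeneity of degree $0$. We prove that
\begin{equation}
\label{eq:LowerGoal}
\liminf_{k\to\infty}\delta(\Omega,k)/L^d\geq\gamma_d(\max\Phi-\min\Phi).
\end{equation}
This suffices for Theorem \ref{th:Limit}. Indeed, on a compact Riemannian manifold the distance to a point is a uniform limit of smooth $1$-Lipschitz functions \cite{GW}, so $\max\Phi-\min\Phi$ can be taken arbitrarily close to $\Delta(K)$.

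We imitate $K$, near each normal direction, by a piece of a zonotope built on the optimal stencil. The convex hull of these pieces has seams, along which a path could find shortcuts. We therefore take the Minkowski sum of many such hulls, whose seams are at different places.

In this section $c,C>0$ depend only on $K$, $\Phi$ and $\Omega$. We fix $0<\ve<1/2$. The further parameters are chosen in the order $\rho$, $h$, $(r,N)$, and finally $k$.

\subsection{Patches}

For $a\in\bS$, let $\tau_a$ be the gradient of $\Phi$ at $a$ for the metric $g$. If it vanishes, let $\tau_a$ be any nonzero vector of $a^\perp$. Define
\[
D_a:=(1-\ve)^{\frac1{d+1}}D(R_a,\tau_a),\qquad F_a(p):=\nu\int_{D_a}|\<e,p\>|\,de,\quad p\in a^\perp.
\]
By Lemma \ref{lem:Optimal}, and since $|\tau_a|_g\leq1$ when $d\Phi(a)\neq0$,
\begin{equation}
\label{eq:Fa}
\nu\int_{D_a}e\otimes e\,de=(1-\ve)R_a,\qquad F_a(p)\geq(1-\ve)\gamma_d\,|\<\nabla\Phi(a),p\>|,\qquad F_a(p)\geq c|p|.
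\end{equation}
The third estimate follows from the first, because the sets $D_a$ are uniformly bounded.

Consider the cylinder $E_a:=\{e+sa;\ e\in D_a,\ |s|\leq1\}$, and let $x_a:=\nabla\sigma(a)$. Let $Z_a$ be the convex body whose support function is
\[
q_a(u):=\big\<x_a-\tfrac\nu2|D_a|\,a,\ u\big\>+\frac\nu2\int_{E_a}|\<e,u\>|\,de.
\]
Let $p,p'\in a^\perp$ have norm at most $c$, so that $|\<e,p\>|,|\<e,p'\>|\leq1$ on $D_a$. We integrate first in $s$, using $\int_{-1}^1|s+y|\,ds=1+y^2$ for $|y|\leq1$, and find
\begin{align}
\label{eq:Quadratic}
q_a(a+p)&=\<x_a,a+p\>+\tfrac{1-\ve}2\<R_ap,p\>,\\
\label{eq:Separating}
F_a(p-p')&=\nu\,\big|\{e\in E_a;\ \<e,a+p\>\<e,a+p'\><0\}\big|.
\end{align}
For a small $\rho>0$, the \emph{patch} at $a$ is the set
\[
B_a:=\Hull\{\nabla q_a(a+p);\ p\in a^\perp,\ |p|\leq\rho\}\subseteq Z_a.
\]
Its support function is denoted by $\beta_a$.

\begin{Lemma}
\label{lem:Patch}
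One can choose $\rho>0$ and $c_\ve>0$ such that, for all $a,u\in\bS$,
\[
c_\ve|u-a|^2\leq\sigma(u)-\beta_a(u)\leq C|u-a|^2.
\]
\end{Lemma}

\begin{proof}
Since $K$ is regular, $\sigma(u)-\<x_a,u\>$ lies between $c|u-a|^2$ and $C|u-a|^2$. The upper estimate follows, because $x_a=\nabla q_a(a)\in B_a$.

By Taylor's formula and \eqref{eq:Quadratic}, $(\sigma-q_a)(a+p)\geq\frac\ve4\<R_ap,p\>$ whenever $|p|\leq c\ve$. As $\beta_a\leq q_a$, this proves the lower estimate when $|u-a|\leq c'\ve$, for some constant $c'>0$. For the other directions we use $\beta_a(u)\leq\<x_a,u\>+C\rho$, which also follows from \eqref{eq:Quadratic}. It then suffices to take for $\rho$ a small multiple of $\ve^2$.
\end{proof}

\subsection{Moving the seams}

Given a finite set $\cA\subseteq\bS$ and shifts $b=(b_a)_{a\in\cA}$ in $\R$, we glue the patches into
\[
Q(b):=\Hull\bigcup_{a\in\cA}(B_a-b_aa),\qquad\sigma_{Q(b)}(u)=\max_{a\in\cA}\big(\beta_a(u)-b_a\<a,u\>\big).
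\]
We say that $a$ \emph{rules} a set $U\subseteq\bS$ for $b$ if, at each $u$ in the closure of $U$, this maximum is attained at $a$ and nowhere else. The shifts will be random, a device familiar from low diameter decompositions of graphs \cite{MPX}. Caps of $\bS$ are taken with respect to the Euclidean distance.

\begin{Lemma}
\label{lem:Seams}
For all sufficiently small $h>0$, there are a finite set $\cA\subseteq\bS$, shifts $b^1,\dots,b^N$, a finite family $\cU$ of open caps, and $0<r<\ve$, with the following properties.
\begin{enumerate}
\item Each $Q(b^i)$ is a convex body contained in the interior of $\Omega$.
\item Each closed cap of radius $r$ is contained in some $U\in\cU$.
\item For each $U\in\cU$, there are at least $(1-\ve)N$ indices $i$ such that some $a\in\cA$ rules $U$ for $b^i$. Every point of $U$ is then within distance $h$ of $a$.
\end{enumerate}
\end{Lemma}

\begin{proof}
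Put $\theta:=c_\ve h^2/3$. By Lemma \ref{lem:Patch}, we can choose $\cA$ so dense that each $u\in\bS$ admits $a\in\cA$ with $\sigma(u)-\beta_a(u)<\theta$. Let the $b_a$ be independent and uniform in $[0,\theta]$. Then $\sigma-2\theta<\sigma_{Q(b)}\leq\sigma+\theta$ on $\bS$, which gives the first point for small $h$. If $|u-a|\geq h$, then $\beta_a(u)-b_a\<a,u\>\leq\sigma(u)-2\theta$. The maximum at $u$ is thus attained only at points $a$ with $|u-a|<h$.

Fix $u\in\bS$. For these points $a$ one has $\<a,u\>>0$, so the competing values are independent and have continuous laws. The maximizer is almost surely unique, and by continuity it then rules a neighborhood of $u$. Hence there is $r_u>0$ such that the cap of center $u$ and radius $r_u$ is ruled by some $a$ with probability greater than $1-\ve$.

Cover $\bS$ by finitely many of the open caps of center $u$ and radius $r_u/2$, and let $\cU$ consist of the concentric caps of radius $r_u$. The second point holds for small $r$. The third one holds with positive probability for $N$ independent copies of $b$, when $N$ is large, by the law of large numbers.
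\end{proof}

\subsection{The lattice polytopes}

Split $\cI$ into $N$ classes $\cI_1,\dots,\cI_N$, each of which satisfies \eqref{eq:Density} with $\nu/N$ in place of $\nu$. An independent uniform assignment has this property almost surely. To see this, apply Hoeffding's inequality and the Borel--Cantelli lemma to each cube with rational vertices.

For $1\leq i\leq N$ and $a\in\cA$, consider the zonotope
\[
\sum_{e\in\cI_i\cap LE_a}[0,e].
\]
Once centered and multiplied by $N/k$, its support function tends to $\frac\nu2\int_{E_a}|\<e,u\>|\,de$. It therefore has a lattice translate $Z^k_{i,a}$ such that $(N/k)Z^k_{i,a}\to Z_a-b^i_aa$. Let $B^k_{i,a}$ be the convex hull of the faces of $Z^k_{i,a}$ exposed by the directions $a+p$, with $p\in a^\perp$ and $|p|\leq\rho$. We define the lattice polytopes
\[
Q_i^k:=\Hull\bigcup_{a\in\cA}B^k_{i,a},\qquad P_k:=Q_1^k+\dots+Q_N^k.
\]

When convex functions converge, their subgradients converge uniformly on compact subsets of an open set where the limit is $C^1$. Thus $(N/k)B^k_{i,a}\to B_a-b^i_aa$, and $(N/k)Q_i^k\to Q(b^i)$. For large $k$, the polytope $P_k$ is consequently $d$-dimensional and contained in $k\Omega$.

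We choose $h\leq\rho/2$. If $a$ rules $U\in\cU$ for $b^i$, then for large $k$ the sets $Q_i^k$, $B^k_{i,a}$ and $Z^k_{i,a}$ have the same support function on $U$. Each direction of $U$ then exposes the same face in all three. In particular:
\begin{equation}
\label{eq:Face}
\begin{array}{c}
\text{if $u\in U$ is orthogonal to $e\in\cI_i\cap LE_a$,}\\
\text{then the face of $P_k$ exposed by $u$ contains a segment parallel to $e$.}
\end{array}
\end{equation}

\begin{Lemma}
\label{lem:Count}
Assume that $h$ is small enough, and then that $k$ is large enough. Let $a$ rule $U\in\cU$ for $b^i$, and let $u,u'\in U$ satisfy $|u-u'|=r$. Then
\[
\#\{e\in\cI_i\cap LE_a;\ \<e,u\>\<e,u'\><0\}\geq(1-\ve)^3\,\gamma_d\,\frac{L^d}N\,|\Phi(u)-\Phi(u')|.
\]
\end{Lemma}

\begin{proof}
The directions $u,u'$ are positive multiples of $a+p$ and $a+p'$, where $p,p'\in a^\perp$ satisfy $|p|,|p'|\leq2h$ and $|p-p'|\geq r$. Write $F:=F_a(p-p')$.

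By \eqref{eq:Separating}, the cardinality under consideration is $(F+o(1))L^d/N$. The error term is uniform in $u,u'$. Indeed the boundary of the set in \eqref{eq:Separating} lies in $\partial E_a$ and two hyperplanes, so these sets are uniformly approximated, from inside and outside, by unions of cells of one fine grid. Since $F\geq cr$ by \eqref{eq:Fa}, the cardinality is at least $(1-\ve)FL^d/N$ for large $k$.

Next, $\Phi(u)-\Phi(u')$ differs from $\<\nabla\Phi(a),p-p'\>$ by at most $Ch|p-p'|$. Both lower bounds of \eqref{eq:Fa} together give
\[
(1+Ch)F\geq(1-\ve)\gamma_d|\Phi(u)-\Phi(u')|.
\]
We conclude by requiring $Ch\leq\ve$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:LowerGoal}]
Choose $u_0,u_1\in\bS$, orthogonal to no nonzero integer vector, such that $\Phi(u_1)-\Phi(u_0)\geq\max\Phi-\min\Phi-\ve$. They expose two vertices of $P_k$. Consider any path of $n$ edges between these vertices.

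Going through the successive normal cones, we obtain a continuous curve $\Gamma:[0,1]\to\bS$ from $u_0$ to $u_1$. It can be chosen so that $\Gamma(t)$ exposes a vertex of $P_k$, except at $n$ times at which it exposes an edge. Set $t_0:=0$, and let $t_{j+1}$ be the first time after $t_j$ at which $|\Gamma(t)-\Gamma(t_j)|=r$. By uniform continuity this process stops, at some $t_J$ with $|\Gamma(t_J)-u_1|<r$.

For $j<J$, the arc $\Gamma([t_j,t_{j+1}])$ lies in some $U\in\cU$. At least $(1-\ve)N$ indices $i$ have a point $a$ ruling $U$. We apply Lemma \ref{lem:Count} to each of them, with the endpoints of the arc. Every vector $e$ counted there is orthogonal to $\Gamma(t)$ for some $t_j<t<t_{j+1}$. By \eqref{eq:Face}, $\Gamma(t)$ then exposes an edge parallel to $e$. The classes $\cI_i$ are disjoint, so these vectors are pairwise non-parallel, and the corresponding times are distinct. Summing over $i$ and $j$,
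\[
n\geq(1-\ve)^4\gamma_dL^d\sum_{j<J}\big|\Phi(\Gamma(t_{j+1}))-\Phi(\Gamma(t_j))\big|\geq(1-\ve)^4\gamma_dL^d\,(\max\Phi-\min\Phi-C\ve).
\]
This holds for all large $k$, and $\ve$ is arbitrary.
\end{proof}

\section{Affine diameters in the cube}
\label{sec:Affine}

\subsection{Proof of Theorem \ref{th:Cube}}

\paragraph{Upper estimate.}
Let $K\subseteq[0,1]^d$ be regular. We represent directions by the points of the boundary of $[-1,1]^d$. On the facet $u=(p,1)$, with $p\in[-1,1]^{d-1}$, put $s(p):=\sigma_K(p,1)$. By homogeneity $\det D^2s=|u|^{-(d+1)}\det R_{u/|u|}$, and \eqref{eq:Metric} becomes
\[
g=(\det D^2s)^{\frac1{d+1}}D^2s.
\]
The map $\nabla s$ is injective, with values in $[0,1]^{d-1}$. Hence $\int\det D^2s\leq1$.

Fix $p_0$ in the facet, let $w$ be uniform in the facet, and set $p_t:=p_0+t(w-p_0)$. The point $p_t$ is uniform in a cube of side $2t$. By Jensen's inequality,
\[
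\mathbb E\int_0^1(\det D^2s(p_t))^{\frac1{d+1}}\,dt\leq\int_0^1t^{-\frac{d-1}{d+1}}\,dt=\frac{d+1}2.
\]
In addition,
\[
\int_0^1\<D^2s(p_t)\dot p_t,\dot p_t\>\,dt=\<\nabla s(w)-\nabla s(p_0),w-p_0\>\leq2(d-1).
\]
By the Cauchy--Schwarz inequality, the expected length of the path $(p_t)$ is at most $\sqrt{d^2-1}<d$. Using the same $w$ for two starting points, we see that each facet has diameter at most $2d$. Any two directions are joined through at most three facets, so $\Delta(K)\leq6d$.

\paragraph{Lower estimate.}
Let $\eta:=\mathrm e^{-(d+1)}$. For $x\in(-1,1)^{d-1}$ and $y\in\R$, define
\[
H(x):=\frac\eta{\prod_i(1-x_i^2)},\qquad\psi:=\ln H,\qquad f(x,y):=H(x)+y^2.
\]
The Hessian of $\psi$ is diagonal, with entries $2(1+x_i^2)/(1-x_i^2)^2$, and $D^2H=H(D^2\psi+\nabla\psi\otimes\nabla\psi)$. Thus $D^2f$ is positive definite, and $K:=\{f\leq1\}$ is a regular body in $[-1,1]^d$. The usual formulas for the curvature of a level set give, on $\partial K$,
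\[
g=V^{-\frac1{d+1}}\,D^2f,\qquad V:=\det(D^2f)\,\<(D^2f)^{-1}\nabla f,\nabla f\>.
\]
Let $\lambda:=\<(D^2\psi)^{-1}\nabla\psi,\nabla\psi\>=\sum_i2x_i^2/(1+x_i^2)\leq d-1$. Then
\begin{align*}
\det D^2f&=2H^{d-1}(1+\lambda)\det D^2\psi\leq2d\,4^{d-1}H^{d+1}/\eta^2,\\
\<(D^2f)^{-1}\nabla f,\nabla f\>&=H\lambda/(1+\lambda)+2y^2\leq2.
\end{align*}
Therefore $V\leq d\,4^dH^{d+1}/\eta^2$. Since $D^2f\geq H\,d\psi^2$, we obtain
\[
g\geq\mathrm e^{-2}\,(d\,4^d)^{-\frac1{d+1}}\,d\psi^2.
\]
At the two poles of $\partial K$, where $x=0$, one has $\psi=-(d+1)$. Any curve between them meets $\{y=0\}$, where $\psi=0$. The body $K/2$ fits in a unit cube, and $d\,16^d\leq17^{d+1}$, so that
\[
\Delta^*([0,1]^d)\geq2^{-\frac d{d+1}}\Delta(K)\geq\frac{2(d+1)}{\mathrm e}\,(d\,16^d)^{-\frac1{2(d+1)}}\geq\frac{2(d+1)}{\mathrm e\sqrt{17}}\geq\frac d6.
\]

\subsection{Proof of Theorem \ref{th:Conj}}

Only the upper bound in \eqref{eq:Zono} is needed, and we recall its short proof. Consider a lattice zonotope in $[0,k]^d$, with $n$ pairwise non-parallel generators. Its normal fan is an arrangement of $n$ hyperplanes, so its diameter is at most $n$. The $\ell^1$ norms of the generators add up to at most $dk$. For any $t>0$ we deduce, using \eqref{eq:Density},
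\[
n\leq\frac{dk}{tL}+\sum_{e\in\cI}\Big(1-\frac{|e|_1}{tL}\Big)_+=\Big(\frac dt+\frac{\nu\,2^dt^d}{(d+1)!}+o(1)\Big)L^d.
\]
The choice $t=(d+1)/z_d$ gives $n\leq(z_d+o(1))L^d$.

The ball inscribed in $[0,1]^d$ has affine diameter $\pi\,2^{-d/(d+1)}$. Hence
\[
\Big(\frac{c_d}{z_d}\Big)^{d+1}\geq r_d:=\frac{d!\;\omega_{d-1}\,\pi^{d+1}}{2^{2d-1}(d+2)^{(d+2)/2}}.
\]
The first two values are
\[
r_3=\frac{3\pi^5}{16\cdot5^{5/2}}>1.02,\qquad r_4=\frac{\pi^6}{864}>1.11.
\]
Finally $\omega_{d+1}=2\pi\omega_{d-1}/(d+1)$, and $(1-1/x)^x$ increases with $x>1$. For all $d\geq3$, therefore,
\[
\frac{r_{d+2}}{r_d}=\frac{\pi^3}8\Big(\frac{d+2}{d+4}\Big)^{\frac{d+4}2}\geq\frac{\pi^3}8\Big(\frac57\Big)^{\frac72}>1.19.
\]
Thus $r_d>1$ for all $d\geq3$, and the theorem follows. For instance $z_3\approx2.441$, whereas $c_3>2.456$.

\section*{Conclusion and perspectives}

In fixed dimension, the largest diameter of a lattice polytope is governed by a problem of affine differential geometry. The arithmetic of the lattice enters only through the density of irreducible vectors. Zonotopes are optimal in the plane, where a stencil is an interval. From dimension three on, a stencil can be oriented along the paths that it has to obstruct, and this freedom produces longer diameters.

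Several questions remain. We do not know the value of $\Delta^*([0,1]^d)$ for any $d\geq3$, nor whether $c_d/d$ converges. Our construction does not identify the smallest $k$ for which $\delta(d,k)>\delta_z(d,k)$. Lastly, the inequality $\delta(d,k)\leq\lfloor(k+1)d/2\rfloor$ is still open when $k$ is not large in terms of $d$.

\begin{thebibliography}{99}
\bibitem{AZ} D. Acketa and J. \v Zuni\'c. On the maximal number of edges of convex digital polygons included into an $m\times m$-grid. \emph{J. Combin. Theory Ser. A}, 69:358--368, 1995.
\bibitem{AFP} L. Ambrosio, N. Fusco, and D. Pallara. \emph{Functions of Bounded Variation and Free Discontinuity Problems}. Oxford University Press, 2000.
\bibitem{Andrews} G. E. Andrews. A lower bound for the volume of strictly convex bodies with many boundary lattice points. \emph{Trans. Amer. Math. Soc.}, 106:270--279, 1963.
\bibitem{BP} I. B\'ar\'any and M. Prodromou. On maximal convex lattice polygons inscribed in a plane convex set. \emph{Israel J. Math.}, 154:337--360, 2006.
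\bibitem{DH} D. Dadush and N. H\"ahnle. On the shadow simplex method for curved polyhedra. \emph{Discrete Comput. Geom.}, 56:882--909, 2016.
\bibitem{DPM} A. Del Pia and C. Michini. On the diameter of lattice polytopes. \emph{Discrete Comput. Geom.}, 55:681--687, 2016.
\bibitem{DMO} A. Deza, G. Manoussakis, and S. Onn. Primitive zonotopes. \emph{Discrete Comput. Geom.}, 60:27--39, 2018.
\bibitem{DP18} A. Deza and L. Pournin. Improved bounds on the diameter of lattice polytopes. \emph{Acta Math. Hungar.}, 154:457--469, 2018.
\bibitem{DP22} A. Deza and L. Pournin. Primitive point packing. \emph{Mathematika}, 68:979--1007, 2022.
\bibitem{DPS} A. Deza, L. Pournin, and N. Sukegawa. The diameter of lattice zonotopes. \emph{Proc. Amer. Math. Soc.}, 148:3507--3516, 2020.
\bibitem{GW} R. E. Greene and H. Wu. $C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 12:47--84, 1979.
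\bibitem{KO} P. Kleinschmidt and S. Onn. On the diameter of convex polytopes. \emph{Discrete Math.}, 102:75--77, 1992.
\bibitem{MPX} G. L. Miller, R. Peng, and S. C. Xu. Parallel graph decompositions using random shifts. In \emph{Proc. SPAA}, pages 196--203, 2013.
\bibitem{Mirebeau} J.-M. Mirebeau. Adaptive, anisotropic and hierarchical cones of discrete convex functions. arXiv:1402.1561, 2014.
\bibitem{Naddef} D. Naddef. The Hirsch conjecture is true for $(0,1)$-polytopes. \emph{Math. Programming}, 45:109--110, 1989.
\bibitem{Schneider} R. Schneider. \emph{Convex Bodies: The Brunn--Minkowski Theory}. Cambridge University Press, second edition, 2014.
\end{thebibliography}

\end{document}
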